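\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\un}{\mathrm{un}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Bd}{Bd}
\DeclareMathOperator{\Pic}{Pic}
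\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Homology of Chevalley groups over function fields]{The $p$-Local Homology of Chevalley Groups\\ over Function Fields of Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$ and $G$ a split, simply connected semisimple group. Harder showed that the integral homology of the discrete group $G(K)$ is torsion in positive degrees. A theorem of Geisser and Levine excludes $p$-torsion for special linear groups in the stable range. We show that there is no $p$-torsion in any degree, for every Dynkin type and every $p$. In particular, every connected reductive group over $\overline{\FF_p(t)}$ has the mod $p$ homology of a point when made discrete.
\end{abstract}

\maketitle

\section{Introduction}

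Let $K$ be the function field of a smooth, projective, geometrically connected curve $C$ over a finite field $\FF_q$ of characteristic $p$. By a \emph{Chevalley group} we mean a split, simply connected semisimple group $G$, such as $\SL_n$, $\mathrm{Sp}_{2n}$, $\mathrm{Spin}_n$ or $E_8$. We regard $G(K)$ as a discrete group and study $H_i(G(K),\ZZ)$ for $i>0$. The following facts are known.
\begin{enumerate}
\item These groups are torsion. This follows from Harder's vanishing theorem for $S$-arithmetic groups \cite{Har77} by enlarging $S$.
\item The group $H_1$ is zero. If $G$ is simple and not symplectic, then $H_2$ is $K_2(K)$ \cite{Mat69}, an infinite group without $p$-torsion \cite{BaT73}.
\item The groups $K_i(K)$ have no $p$-torsion \cite{GeLe00}. By (1) and homological stability \cite{NS89,Sch17}, neither has $H_i(\SL_n(K),\ZZ)$ for $i<n$.
\item Over $\overline{\FF}_p$ one has $H_i(G(\overline{\FF}_p),\FF_p)=0$ for all $i>0$ \cite{Qui72,Hil80}.
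\end{enumerate}

They raise the question whether the homology of $G(K)$ contains any $p$-torsion at all. The method of (3) says nothing outside a stable range, and the exceptional groups belong to no stable family. The proof of (4) uses the transfer to a Borel subgroup of index prime to $p$, which does not exist over $K$. Our main result answers the question for all types.

\begin{theorem*}(see Theorem \ref{T:main})
For every Chevalley group $G$ one has
\[H_i(G(K),\ZZ_{(p)})=0\quad\text{for all } i>0.\]
Equivalently, every element of $H_i(G(K),\ZZ)$ has finite order prime to $p$.
\end{theorem*}

It follows that (4) remains true over $\overline{\FF_p(t)}$. For this field, that is the analogue with coefficients $\FF_p$ of the Friedlander--Milnor conjecture \cite{FM84}, which concerns coefficients prime to the characteristic. We also obtain the homology of $G(K)$ with coefficients in the $p$-local Steinberg module $\St$.

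The proof is an induction on the rank. Fix a place $\infty$, let $A$ be the ring of functions regular away from $\infty$, and let $\Gamma\subset G(A)$ be a subgroup of Iwahori level. There is a boundary map $\partial$ from the coinvariants $\St_\Gamma$ to the top reduced homology of the quotient of the Tits building by $\Gamma$. Let $\fm$ be the maximal ideal of the Hecke algebra given by the trivial representation modulo $p$. The induction step comes down to showing that $\partial$ is bijective after localization at $\fm$ (Theorem \ref{T:boundary}).

For this we identify $\St_\Gamma$ with the $p$-integral harmonic cochains on the Bruhat--Tits building at $\infty$. Surjectivity of $\partial$ then says that certain Eisenstein series have denominators prime to $p$, which we deduce from their functional equation. Injectivity follows once we know that no cusp form of the relevant kind is congruent to the trivial representation at every place. Here we use the Galois representations of V.~Lafforgue and Genestier--Lafforgue.

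The description of $\St$ by simplices with no $p$-torsion in their stabilizers is due to Serre in rank one \cite[II.2.9]{Ser80}, and the link with harmonic cochains to Teitelbaum \cite{Tei91}. For principal congruence subgroups of $\GL_n$, B\"ockle and Chinthalagiri Venkata \cite{BC26} prove that the remaining, unstable, simplices form a complex homotopy equivalent to the Tits building. They adapt an argument of Quillen and Grayson \cite{Gra82}, and they propose a comparison with apartments and harmonic cochains. In \S4 we use the same covering technique, with the poset of $p$-subgroups as in \cite{Bro75}, to prove these statements for Chevalley groups. For $\GL_n$, Kondo and Yasuda \cite{KY21} construct harmonic cochains from rational apartments and bound the index of their span. For $\GL_2$ over $\FF_q[t]$ and prime level, Eisenstein congruences, including those at $p$, were studied by P\'al \cite{Pal05}.

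\subsection{Outline of the paper}
\S2 contains preliminaries, and \S3 describes the orbits of parabolic subgroups on Bruhat--Tits buildings. In \S4 we compare the Steinberg module with harmonic cochains. The boundary map is studied in \S5, and the main theorem is deduced in \S6.

\section{Preliminaries on parabolic subgroups and Hecke algebras}

Put $R:=\ZZ_{(p)}$. Homology has coefficients in $R$ unless others are indicated. For a place $v$ we write $K_v$ for the completion, $\mathcal O_v$ for its integers and $q_v=q^{\deg v}$. The adeles are $\bA=K_\infty\times\bA_f$, and $g_C$ is the genus of $C$.

Let $G$ be a Chevalley group of rank $r\ge1$ with Borel subgroup $B=TN$, positive roots $\Phi^+$, simple roots $\Delta$ and half sum of positive roots $\rho$. The lattice $Y:=X_*(T)$ has the simple coroots as a basis. The Weyl group $W$ has length function $\ell$, sign character $\epsilon$ and longest element $w_0$.

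For $J\subset\Delta$ let $P_J=L_JN_J$ be the standard parabolic subgroup. The derived group $G_J$ of $L_J$ is a Chevalley group with Weyl group $W_J$ and coroot lattice $Y_J$. The quotient $S_J:=P_J/G_JN_J$ is the split torus with cocharacter lattice $Y/Y_J$. By strong approximation, $G_JN_J(K)$ is dense in $G_JN_J(\bA_f)$.

\subsection{The Tits building and the Steinberg module}

We orient the simplices of every building by ordering the types. A top-dimensional cycle is then a function on chambers whose sum around each panel is zero. For such a cycle $\zeta$ in a spherical building and any chamber $\xi_0$, retraction onto an apartment with centre $\xi_0$ gives
\begin{equation}\label{E:opp}
\zeta(\xi_0)=\epsilon(w_0)\sum_{\xi\text{ opposite }\xi_0}\zeta(\xi).
\end{equation}

Let $\cT$ be the Tits building of $G(K)$. Its augmented chain complex, shifted by one, is
\[D_\bullet,\qquad D_j=\bigoplus_{|J|=r-j}R[G(K)/P_J(K)].\]
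By the Solomon--Tits theorem its only homology is the \emph{Steinberg module} $\St:=H_r(D_\bullet)$. This is generated over $R[G(K)]$ by the class $\zeta_0=\sum_w\epsilon(w)[wB]$ of the standard apartment.

\begin{lem}(cf.\ \cite[Cor.~1.8]{Qui78}, \cite[Lem.~1.9]{Gra82})\label{L:cover}
Let $\cP$ be a poset and $Z$ a simplicial complex with contractible subcomplexes $Z^Q$, $Q\in\cP$, which decrease as $Q$ increases. Suppose that $\{Q\mid\sigma\subset Z^Q\}$ is contractible for every simplex $\sigma$. Then there is a homotopy equivalence $|\cP|\to Z$ sending each simplex $Q_0<\dots<Q_j$ into $Z^{Q_0}$.
\end{lem}

\begin{proof}
The carrier lemma gives a map $a$ with the last property. By the cited results, both projections of $\bigcup_Q|\cP_{\le Q}|\times Z^Q\subset|\cP|\times Z$ are homotopy equivalences. The maps $a\circ\mathrm{pr}_1$ and $\mathrm{pr}_2$ send each cell $(Q_0<\dots<Q_j)\times\sigma$ into $Z^{Q_0}$, so they are homotopic.
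\end{proof}

\begin{lem}(cf.\ \cite[\S1]{NS89})\label{L:levi}
The map $H_*(P_J(K))\to H_*(L_J(K))$ is an isomorphism.
\end{lem}

\begin{proof}
It suffices to check this with coefficients $\QQ$ and $\FF_p$. The first case is clear, because $N_J(K)$ is locally finite.

Choose a central cocharacter $\lambda$ of $L_J$ with positive weights on $N_J$. Then $N_J(K)$ has an $L_J(K)$-stable central series whose quotients are $K$-vector spaces $V_j$, $j\ge1$, with $\lambda(a)$ acting on $V_j$ by $a^j$. The mod $p$ homology of an $\FF_p$-vector space is built from exterior and divided powers. So for $b>0$ the module $H_b(N_J(K),\FF_p)$ has a finite filtration by subquotients of products $V_{j_1}\otimes_{\FF_p}\dots\otimes_{\FF_p}V_{j_m}$ with $m\ge1$.

Let $V\subset K$ be a finite $\FF_p$-subspace of dimension greater than $d=\sum j_i$. On such a product, $\lambda(a)$ is a homogeneous polynomial of degree $d$ in the coordinates of $a\in V$. Each monomial omits a coordinate, so $\sum_{a\in V\setminus0}\lambda(a)$ acts as zero. This element of $\FF_p[L_J(K)]$ is central of augmentation $-1$, and therefore acts as $-1$ on the homology of $L_J(K)$ with coefficients in any of the subquotients. Hence $H_*(L_J(K),H_b(N_J(K),\FF_p))=0$ for $b>0$.
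\end{proof}

\subsection{Central Hecke operators}

Let $I_v\subset G(\mathcal O_v)$ be the Iwahori subgroup attached to $B$. We view unramified characters of $T(K_v)$ as homomorphisms $\chi:Y\to\CC^\times$. An irreducible representation has \emph{parameter} $\chi$ if it is a subquotient of the normalized principal series of $\chi$. The parameter is unique up to $W$. The trivial and the Steinberg representation both have parameter $\delta_v^{1/2}:\mu\mapsto q_v^{-\langle\rho,\mu\rangle}$.

By a theorem of Bernstein, the centre of the complex Iwahori--Hecke algebra has a basis $z_{v,\lambda}$, indexed by the dominant $\lambda\in Y$, where $z_{v,\lambda}$ acts in parameter $\chi$ by
\[z_{v,\lambda}(\chi)=q_v^{\langle\rho,\lambda\rangle}\sum_{\mu\in W\lambda}\chi(\mu).\]
These elements are $\ZZ$-linear combinations of double cosets \cite{Vig06}. Note that $z_{v,\lambda}(\delta_v^{1/2})$ is an integer congruent to $1$ modulo $p$.

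We fix an isomorphism $\CC\simeq\overline{\QQ}_p$ and write $a\equiv1$ if $|a-1|_p<1$.

\begin{defi}
\begin{itemize}
\item[(i)] Let $\TT$ be the polynomial ring over $R$ on the $z_{v,\lambda}$ with $v\neq\infty$. Define $\deg:\TT\to R$ by $z_{v,\lambda}\mapsto z_{v,\lambda}(\delta_v^{1/2})$, and put $\fm:=\deg^{-1}(pR)$.
\item[(ii)] A parameter is \textbf{$p$-trivial} if it has a representative $\chi$ with $q_v^{\langle\rho,\mu\rangle}\chi(\mu)\equiv1$ for all $\mu\in Y$.
\end{itemize}
\end{defi}

\begin{lem}\label{L:slopes}
Define $\nu$ by $|\chi(\mu)|_p=|q_v|_p^{-\langle\nu,\mu\rangle}$, and choose $\chi$ in its $W$-orbit so that $\nu$ is dominant.
\begin{itemize}
\item[(i)] If all $z_{v,\lambda}(\chi)$ are $p$-integral, then $\langle\nu-\rho,\lambda\rangle\le0$ for all dominant $\lambda$.
\item[(ii)] If $z_{v,\lambda}(\chi)\equiv1$ for all $\lambda$, then $\chi$ is $p$-trivial.
\end{itemize}
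\end{lem}

\begin{proof}
Put $x_\mu=q_v^{\langle\rho,\lambda\rangle}\chi(\mu)$ for $\mu\in W\lambda$. The power sums of the $x_\mu$ are the $z_{v,n\lambda}(\chi)$. If these are integral, then $\sum_\mu(1-x_\mu u)^{-1}$ has no pole with $|u|_p<1$. So all $x_\mu$ are integral, and (i) follows.

In (ii), $x_\lambda$ has the largest absolute value among the $x_\mu$, so it is a unit. Hence $\nu=\rho$. The other $x_\mu$ are then non-units, and $x_\lambda\equiv1$. Finally, the dominant elements generate $Y$.
\end{proof}

\section{Bruhat--Tits buildings and parabolic orbits}

Let $X_v$ be the Bruhat--Tits building of $G(K_v)$. Its standard apartment $\Sigma_v=Y\otimes\mathbb R$ contains the origin $x_v$ and the chamber $c_v$, with stabilizers $G(\mathcal O_v)$ and $I_v$.

Each $N_J(K_v)$-orbit in $X_v$ meets $L_J(K_v)\Sigma_v$ in one point, and this subspace is the product of the building of $G_J$ with a Euclidean space \cite[\S7.6]{BrT72}. Consequently
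\begin{equation}\label{E:domain}
G_JN_J(K_v)\backslash X_v=(Y_J\rtimes W_J)\backslash\Sigma_v.
\end{equation}
The right side is the convex subcomplex of $\Sigma_v$ on which all positive roots of $G_J$ take values in $[0,1]$.

\begin{defi}
Let $\cC_\bullet$ be the cellular chain complex of the restricted product $\prod'_{v\ne\infty}X_v$, formed with respect to the vertices $x_v$.
\end{defi}

This is a resolution of $R$. Each $\cC_j$ is a direct sum of modules $R[G(\bA_f)/U']$, where $U'$ is a product of parahoric subgroups containing the $I_v$, almost all equal to $G(\mathcal O_v)$. The action of a central element $z_{v,\lambda}$ on $R[G(K_v)/I_v]$ descends to every parahoric level, compatibly with the projections. Thus $\TT$ acts on $\cC_\bullet$ by $G(\bA_f)$-equivariant chain maps. The augmentation $\cC_\bullet\to R$ is $\TT$-linear if $\TT$ acts on $R$ through $\deg$.

\begin{lem}\label{L:parabolic}
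The coinvariants $(\cC_\bullet)_{P_J(K)}$ compute $H_*(S_J(K))$. If $G_J(K)$ is $R$-acyclic, then the natural map $H_*(P_J(K))\to H_*((\cC_\bullet)_{P_J(K)})$ is an isomorphism.
\end{lem}

\begin{proof}
By strong approximation, $(\cC_\bullet)_{G_JN_J(K)}$ is the chain complex of the restricted product of the convex sets \eqref{E:domain}. So it resolves $R$. An element of $S_J(K)$ fixing a cell is bounded at every $v\ne\infty$. It therefore lies in $S_J(\FF_q)$, a group of order prime to $p$. Hence the resolution is projective over $R[S_J(K)]$, which proves the first assertion.

The map in the second assertion is then induced by $P_J(K)\to S_J(K)$. It is an isomorphism by Lemma \ref{L:levi} and the spectral sequence of the extension $G_J(K)\to L_J(K)\to S_J(K)$.
\end{proof}

From now on $\fn$ is a finite non-empty set of places different from $\infty$, and
\[U=U_\fn:=\prod_{v\in\fn}I_v\times\prod_{v\notin\fn\cup\{\infty\}}G(\mathcal O_v),\qquad\Gamma:=G(K)\cap U.\]
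Thus $G(\bA_f)/U=G(K)/\Gamma$. The complex $D_\bullet\otimes_{G(K)}R[G(\bA_f)/U]=(D_\bullet)_\Gamma$ has terms $R[\Omega_J]$, where by \eqref{E:domain} and strong approximation
\[\Omega_J:=P_J(K)\backslash G(\bA_f)/U=\big((Y/Y_J)\otimes\Pic A\big)\times(W_J\backslash W)^{\fn}.\]

\begin{lem}\label{L:shell}
The homology of $(D_\bullet)_\Gamma$ is concentrated in degree $r$.
\end{lem}

\begin{proof}
For $J'\subset\Delta$ let $R_{J'}$ be the functor on subsets $J\subset\Delta$ with value $R$ if $J\subset J'$ and $0$ otherwise, the maps between non-zero values being identities. Its total complex is acyclic if $J'\ne\emptyset$, and lies in degree $r$ if $J'=\emptyset$. Moreover $R_{J'}\otimes R_{J''}=R_{J'\cap J''}$. So it suffices to filter each tensor factor of $J\mapsto R[\Omega_J]$ by such functors.

For $J\mapsto R[W_J\backslash W]$, add the cosets of the elements $w\in W$ one at a time, in order of length. The quotient contributed by $w$ is $R_{J'}$ with $J'=\{\alpha\mid\ell(s_\alpha w)>\ell(w)\}$. There is one further factor for each $\alpha\in\Delta$, equal to $R[\Pic A]$ if $\alpha\notin J$ and to $R$ otherwise. It is the sum of $R_\Delta$ and copies of $R_{\Delta\setminus\{\alpha\}}$.
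\end{proof}

\begin{defi}
Put $\Bd:=H_r((D_\bullet)_\Gamma)$. It consists of the functions $\Omega_\emptyset\to R$ with sum zero on each fibre of each map $\Omega_\emptyset\to\Omega_{\{\alpha\}}$. The \textbf{boundary map}
\[\partial:\St_\Gamma=\St\otimes_{G(K)}R[G(\bA_f)/U]\longrightarrow\Bd\]
is the $\TT$-linear map induced by $\St\subset D_r$.
\end{defi}

\section{The Steinberg module and harmonic cochains (after Serre and Teitelbaum)}

In this section we write $X=X_\infty$ and $\Sigma=\Sigma_\infty$. The translates of $\Sigma$ under $G(K)$ are the \emph{rational apartments}. A \emph{harmonic cochain} is a function on the chambers of $X$ whose sum around each panel is zero.

\subsection{Stable chains}

The stabilizer in $\Gamma$ of a cell of $X$ is finite. It embeds in $I_v$ for $v\in\fn$, so it has a unique Sylow $p$-subgroup, whose index divides $(q_v-1)^r$.

\begin{defi}
A cell is \textbf{stable} if this Sylow subgroup is trivial. The other cells form the subcomplex $X^{\un}$.
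\end{defi}

Since $\Gamma$ has finite covolume \cite{Har69}, the sum of $|\Gamma_c|^{-1}$ over the orbits of chambers converges. So there are finitely many orbits of stable cells, and the modules $C_j:=C_j(X,X^{\un};R)$ are finitely generated and projective over $R[\Gamma]$.

Identify $\partial\Sigma\subset\cT$ with the unit sphere of $\Sigma$. For each vertex $P$ of $\partial\Sigma$, let $\mathrm{star}(P)$ be its closed star in the barycentric subdivision. Choose a non-trivial finite subgroup $Q_P\subset\Gamma$ of the unipotent radical of $P$. The roots of this radical are positive on $\mathrm{star}(P)$. Therefore
\begin{equation}\label{E:fix}
Q_P\text{ fixes }\mathrm{star}(P)\subset\cT,\text{ and fixes }a\cdot\mathrm{star}(P)\subset\Sigma\text{ for all }a\gg0.
\end{equation}
The $Q_P$ can be taken arbitrarily large, and the same applies to every rational apartment. Hence \emph{a rational apartment contains only finitely many stable chambers, and only finitely many chambers of each $\Gamma$-orbit}.

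For $\zeta\in\St$ and $g\in G(K_\infty)$ put
\begin{equation}\label{E:h}
h_\zeta(gc_\infty):=\sum_{\xi\in gI_\infty B}\zeta(\xi)=\epsilon(w_0)\sum_{\xi\in gI_\infty w_0B}\zeta(\xi),
\end{equation}
where the orbits are taken in $(G/B)(K_\infty)$. The first sum is the coefficient of $gc_\infty$ in the image of $\zeta$ in the link of $gx_\infty$. The equality is \eqref{E:opp} in this link. The map $\zeta\mapsto h_\zeta$ is $G(K)$-equivariant.

\begin{lem}\label{L:h}
\begin{itemize}
\item[(i)] The function $h_{\zeta_0}$ is the fundamental cycle of $\Sigma$. In particular, every $h_\zeta$ is harmonic.
\item[(ii)] A finite rational combination of chambers on which all $h_\zeta$ vanish is annihilated by every harmonic cochain.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $x=gx_\infty$. If $x\in\Sigma$, then $\partial\Sigma$ maps isomorphically onto the link of $x$ in $\Sigma$. Otherwise let $x'$ be the point of $\Sigma$ nearest to $x$. As $X$ is CAT(0), every direction from $x$ to $\partial\Sigma$ makes an angle of at most $\pi/2$ with the direction to $x'$. So the map from $\partial\Sigma$ to the link of $x$ is null-homotopic, and the image of the top-dimensional cycle $\zeta_0$ is zero.

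(ii) The quotient of $\QQ[G(K_\infty)/I_\infty]$ by the panel sums is the Steinberg representation of $G(K_\infty)$, which is irreducible \cite{Bor76}. The common kernel of the $h_\zeta$ in it is a proper subspace stable under the dense subgroup $G(K)$. Hence it is zero.
\end{proof}

We will use a theorem of Gille \cite[Thm.~2]{Gil02}: if $[K:K^p]\le p$ and $G$ is semisimple and simply connected, then every unipotent subgroup of $G(K)$ lies in the unipotent radical of a parabolic $K$-subgroup. It applies to global function fields.

\begin{thm}(cf.\ \cite[\S\S4--5]{BC26})\label{T:stable}
The homology of $C_\bullet$ is concentrated in degree $r$. Restricting $h_\zeta$ to the stable chambers gives an isomorphism $\St\to H_r(C_\bullet)$.
\end{thm}

\begin{proof}
Let $\cP$ be the poset of non-trivial finite $p$-subgroups of $\Gamma$. We apply Lemma \ref{L:cover} to their fixed point sets in $X^{\un}$ (subdivided if it is not simplicial) and in $\cT$.

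Each $X^Q$ is non-empty and convex. The groups $Q\in\cP$ fixing a given unstable cell have a largest member. So we obtain a homotopy equivalence $a_X:|\cP|\to X^{\un}$.

By Gille's theorem, each $Q\in\cP$ fixes a chamber of $\cT$. It fixes no opposite chamber, since it is not contained in a torus. Thus $\cT^Q$ contracts along geodesics to the barycentre of the first chamber. Next let $P$ be a proper parabolic $K$-subgroup, and let $\Gamma'\neq1$ be the intersection of $\Gamma$ with its unipotent radical. The poset $\{Q\in\cP\mid Q\subset P\}$ maps to the poset of all finite $p$-subgroups of $(\Gamma\cap P)/\Gamma'$, which has a least element. The preimage of each lower interval is the poset of non-trivial finite subgroups of a non-trivial locally finite $p$-group, and so is directed. By Quillen's fibre lemma \cite[Prop.~1.6]{Qui78}, $\{Q\mid Q\subset P\}$ is contractible. We obtain a homotopy equivalence $a_\cT:|\cP|\to\cT$.

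Since $X$ is contractible, this proves the first assertion and gives an isomorphism
\[\St\simeq\tilde H_{r-1}(X^{\un})\simeq H_r(C_\bullet).\]
We compute it on $\zeta_0$. For a simplex $\tau$ of $\partial\Sigma$, the groups $Q_P$ with $P\in\tau$ lie in a common unipotent group. So they generate a group $Q_\tau\in\cP$, and $\tau\mapsto Q_\tau$ defines a map $j:\partial\Sigma\to|\cP|$. By \eqref{E:fix}, the group $Q_{\tau_0}$ fixes the barycentric simplex $\tau_0<\dots<\tau_i$ both in $\cT$ and on every large sphere in $\Sigma$. By the carrier lemma, $a_\cT j$ is homotopic to the inclusion of $\partial\Sigma$, and $a_Xj$ to the inclusion of a large sphere. Hence $\zeta_0$ maps to the stable part of the fundamental cycle of $\Sigma$, up to a sign depending only on orientation conventions. The same argument applies to every rational apartment, and their classes generate $\St$.
\end{proof}

\begin{cor}\label{C:theta}
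The $R[\Gamma]$-module $\St$ is finitely generated and projective. The map $\Theta:\zeta\mapsto\sum_{\gamma\in\Gamma}h_{\gamma\zeta}$ is an isomorphism from $\St_\Gamma$ onto the module of $\Gamma$-invariant $R$-valued harmonic cochains.
\end{cor}

\begin{proof}
The exact sequence $0\to\St\to C_r\to\dots\to C_0\to0$ splits. Let $\pi:C_r\to\St$ be an equivariant retraction. The sum defining $\Theta$ is finite on each chamber, by the consequence of \eqref{E:fix} noted above. Its value on a stable chamber $c$ is $|\Gamma_c|\in R^\times$ times the coefficient of $c$ in the image of $\zeta$ in $(C_r)_\Gamma$. Since $\St_\Gamma\to(C_r)_\Gamma$ is injective, so is $\Theta$.

For a chamber $c'$, consider the identity
\[f(c')=\sum_{c\text{ stable}}f(c)\,h_{\pi(c)}(c').\]
Only finitely many of the numbers $h_{\pi(c)}(c')$ are non-zero. The identity holds for $f=h_\zeta$, and hence for every harmonic $f$ by Lemma \ref{L:h}(ii). If $f$ is $\Gamma$-invariant, it says that $f=\Theta\big(\sum_cf(c)|\Gamma_c|^{-1}\pi(c)\big)$, where $c$ runs over representatives of the stable orbits.
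\end{proof}

\subsection{Constant terms}

We view $\Gamma$-invariant functions on chambers as functions on $G(K)\backslash G(\bA)/I_\infty U$. Then
\[\Theta(\zeta\otimes\phi)(g)=\sum_{\gamma\in G(K)}h_\zeta(\gamma g_\infty c_\infty)\,\phi(\gamma g_f),\]
which shows that $\Theta$ is $\TT$-linear. Normalize Haar measure so that $N(K)\backslash N(\bA)$ has volume $1$, and write $f_N$ for the constant term of $f$ along $N$. For $g\in G(\bA)$ with $g_\infty\in B(K_\infty)wI_\infty$ put
\[\omega(g):=\epsilon(w)\vol\big(N(\bA)\cap gI_\infty Ug^{-1}\big).\]
Factoring the measure, we write $\omega(g)=\omega_\infty(g_\infty)\omega_f(g_f)$, with the sign in the first factor.

The stabilizer in $N(K_\infty)$ of a panel fixes one adjacent chamber and permutes the other $q_\infty$ transitively. It follows that $\omega_\infty$ is harmonic, and that every $N(K_\infty)$-invariant harmonic cochain is a multiple of it.

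\begin{lem}\label{L:constant}
For $m\in\St_\Gamma$ one has $\Theta(m)_N(g)=(q-1)^r\,\omega(g)\,(\partial m)(g_f)$.
\end{lem}

\begin{proof}
We first show that
\[\int_{N(K_\infty)}h_\zeta(ng_\infty c_\infty)\,dn=\omega_\infty(g_\infty)\,\zeta(B).\]
The integrand has compact support, because an $N(K_\infty)$-orbit of chambers lies in finitely many $\Gamma$-orbits. Both sides are harmonic and $N(K_\infty)$-invariant, so we may take $g_\infty=1$. As $I_\infty w_0B=N(\mathcal O_\infty)w_0B$, the formula follows from the second expression in \eqref{E:h} and from \eqref{E:opp}.

Unfolding, and using $N(\bA_f)g_fU=N(K)g_fU$, we get
\[\Theta(\zeta\otimes\phi)_N(g)=\omega(g)\sum_{\gamma\in G(K)/N(K)}\zeta(\gamma B)\sum_{x\in N(K)g_fU/U}\phi(\gamma x).\]
The group $T(K)$ permutes the $N(K)$-orbits in $B(K)g_fU/U$ transitively, with stabilizer $T(\FF_q)$. So the double sum is $(q-1)^r$ times the same sum with $B$ in place of $N$. The latter is $\partial(\zeta\otimes\phi)(g_f)$.
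\end{proof}

\section{Relating harmonic cochains to their boundary values}

\subsection{Integrality of Eisenstein series}

Put $\fs:=\fn\cup\{\infty\}$, $\Lambda:=Y\otimes\Pic C$ and $\bar\Lambda:=Y\otimes\Pic A$. The Iwasawa decomposition $g\in N(\bA)\,t\,w\,I_\infty U$ assigns to $g\in G(\bA)$ elements $t(g)\in\Lambda$ and $w(g)=(w_v)\in W^\fs$. If $\delta$ is the modulus character of $B$, then
\begin{equation}\label{E:omega}
\omega(g)=\delta(t(g))\,\epsilon(w_\infty)\,q^{(1-g_C)|\Phi^+|}\prod_{v\in\fs}q_v^{-\ell(w_v)}.
\end{equation}

We identify $\CC[\Lambda]$ with the ring of regular functions on the variety of characters $\eta:\Lambda\to\CC^\times$. Let $\phi_w$ be the characteristic function of $w\in W$. For $y\in W$ and a function $\psi$ on $W^\fs$ define
\[\psi_{y,\eta}(g):=\big(\delta^{1/2}\cdot y(\delta^{1/2}\eta)\big)(t(g))\,\psi(w(g)),\qquad E_y(\eta,\psi)(g):=\sum_{\gamma\in B(K)\backslash G(K)}\psi_{y,\eta}(\gamma g).\]
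The series converges absolutely for $|\eta|$ in a non-empty open set. We need the following standard facts; see \cite{Har74} and \cite[I.3.4, II.1.7, IV.1.9--12]{MW95}.
\begin{itemize}
\item[(E1)] The $E_y$ and the intertwining operators $M_y=M_y(\eta)$ are rational in $\eta$, with $M_1=1$, and
\[E_1(\eta,\psi)_N=\sum_y(M_y\psi)_{y,\eta},\qquad E_1(\eta,\psi)=E_{w_0}(\eta,M_{w_0}\psi).\]
\item[(E2)] If $\psi$ and all $M_y\psi$ are regular functions of $\eta$, then so is $E_1(\eta,\psi)(g)$. Its values are automorphic forms whose cuspidal components along all standard $P\ne B$ vanish. Such a form is zero if its constant term along $N$ is zero.
\end{itemize}

The operators $M_y$ are given by the Gindikin--Karpelevich formula and \cite[Thm.~3.4]{Cas80}. Let $s=s_\alpha$ be a simple reflection with $\ell(sy)>\ell(y)$, and put $\beta=y^{-1}\alpha\in\Phi^+$ and $k=\langle\rho,\beta^\vee\rangle\ge1$. Let $\eta_\beta=\eta\circ\beta^\vee$, a character of $\Pic C$. Let $e_v\in\Lambda$ be the element with $\eta(e_v)=\eta_\beta(v)^{-1}$. Then
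\begin{equation}\label{E:M}
M_{sy}=q^{1-g_C}\frac{L(k,\eta_\beta)}{L(k+1,\eta_\beta)}\Big(\bigotimes_{v\in\fs}\mathsf N_v\Big)M_y,
\end{equation}
where, for $\ell(sw)>\ell(w)$ and $x=q_v^ke_v$,
\begin{equation}\label{E:N}
\begin{aligned}
(1-q_vx)\,\mathsf N_v\phi_w&=(1-q_v)\phi_w+(1-x)\phi_{sw},\\
(1-q_vx)\,\mathsf N_v\phi_{sw}&=q_v(1-x)\phi_w+(1-q_v)x\,\phi_{sw}.
\end{aligned}
\end{equation}

Let $\cR$ be the localization of $R[\Lambda]$ at the multiplicative set $1+pR[\Lambda]$. Elements of this set vanish at no character of finite order, so $\cR$ is a ring of rational functions of $\eta$. They become units in $R[\bar\Lambda]$, so the projection $R[\Lambda]\to R[\bar\Lambda]$ extends to $\cR$. Put $\st:=\sum_w\epsilon(w)q_\infty^{-\ell(w)}\phi_w$, and for $w\in W^\fn$
\[\psi^w:=q^{(1-g_C)|\Phi^+|}\ \st\otimes\bigotimes_{v\in\fn}q_v^{-\ell(w_v)}\phi_{w_v}.\]

\begin{lem}\label{L:integral}
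One has $E_1(\eta,\psi^w)(g)\in\cR$ for every $g\in G(\bA)$.
\end{lem}

\begin{proof}
We examine one step \eqref{E:M}. With $d_\infty=\deg\infty$, put
\[Z_\beta(u):=(1-e_\infty u^{d_\infty})(1-q_\infty e_\infty u^{d_\infty})\prod_v(1-e_vu^{\deg v})^{-1}.\]
A divisor class of large degree $n$ contains $(q^{n+1-g_C}-1)/(q-1)$ effective divisors. So $Z_\beta$ is a polynomial in $1+u\,\ZZ[\Lambda][u]$, and $Z_\beta(q^k)$ is a unit of $\cR$.

\underline{\textit{Claim 1.}} The scalar factor in \eqref{E:M}, together with $\mathsf N_\infty$, multiplies $\st$ by
\[-q^{g_C-1}q_\infty\,Z_\beta(q^{k-1})/Z_\beta(q^k).\]
Indeed, by the functional equation the scalar factor is $q^{g_C-1}L(1-k,\eta_\beta^{-1})/L(-k,\eta_\beta^{-1})$. By \eqref{E:N}, $\st$ is an eigenvector of $\mathsf N_\infty$ with eigenvalue
\[\frac{x-q_\infty}{1-q_\infty x}=-q_\infty\frac{1-q_\infty^{k-1}e_\infty}{1-q_\infty^{k+1}e_\infty}.\]
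Multiplying the two gives the claim.

\underline{\textit{Claim 2.}} For $v\in\fn$ let $\mathcal L_y$ be the $\cR$-module with basis $q_v^{-a_y(w)}\phi_w$, $w\in W$, where
\[a_y(w):=\tfrac12\big(\ell(w)-\ell(y)+\ell(y^{-1}w)\big).\]
Then $\mathsf N_v\mathcal L_y\subset\mathcal L_{sy}$.

Suppose $\ell(sw)>\ell(w)$. We have $y^{-1}sw=s_\beta y^{-1}w$ and $(y^{-1}w)^{-1}\beta=w^{-1}\alpha>0$. Hence $\ell(y^{-1}sw)-\ell(y^{-1}w)=2j-1$ with $1\le2j-1\le\ell(s_\beta)$. Moreover
\[2k=\sum_{\gamma>0,\ s_\beta\gamma<0}\langle\gamma,\beta^\vee\rangle\ge\ell(s_\beta)+1,\]
so $1\le j\le k$. With $a=a_y(w)$ one finds
\[a_y(sw)=a+j,\qquad a_{sy}(w)=a+j-1,\qquad a_{sy}(sw)=a.\]
The first line of \eqref{E:N} sends $q_v^{-a}\phi_w$ into $\mathcal L_{sy}$ because $j\ge1$. The second sends $q_v^{-a-j}\phi_{sw}$ into $\mathcal L_{sy}$ because $x\in q_v^j\cR$. This proves Claim 2.

Now $a_1(w)=\ell(w)$ and $a_{w_0}(w)=0$, and $q_\infty^{|\Phi^+|}\st$ has integer coordinates. Following a reduced expression of $w_0$, the two claims show that $M_{w_0}\psi^w$ has coordinates in $\cR$. They also show that every $M_y\psi^w$ has coordinates in $\cR[1/p]$.

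Choose $d\in1+pR[\Lambda]$ such that all $dM_y\psi^w$ are regular and $dM_{w_0}\psi^w$ has coordinates in $R[\Lambda]$. By (E1) and (E2),
\[d\,E_1(\eta,\psi^w)(g)=E_{w_0}(\eta,dM_{w_0}\psi^w)(g)\]
lies in $\CC[\Lambda]$. Since $\delta^{1/2}\cdot w_0\delta^{1/2}=1$, the series defining the right side is a Laurent series in $\eta$ with coefficients in $R$. By uniqueness of Laurent expansions, the function lies in $R[\Lambda]$.
\end{proof}

\begin{prop}\label{P:surj}
The map $\partial$ is surjective.
\end{prop}

\begin{proof}
Let $b\in\Bd$, a function on $\bar\Lambda\times W^\fn$. For a character $\eta$ of the finite group $\bar\Lambda$ put $\psi(\eta):=\sum_{t,w}b(t,w)\eta(t)^{-1}\psi^w$, and let
\[f:=\frac1{|\bar\Lambda|}\sum_\eta E_1(\eta,\psi(\eta)).\]
By Lemma \ref{L:integral}, the function $\eta\mapsto E_1(\eta,\psi(\eta))(g)$ is given by an element of $R[\bar\Lambda]$. The number $f(g)$ is its coefficient at the identity. So $f$ is $R$-valued.

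We claim that $M_{s_\alpha}\psi(\eta)=0$ for each $\alpha\in\Delta$. Here $\beta=\alpha$, $k=1$ and $\eta(e_\infty)=1$. If $\eta_\alpha\ne1$, then $L(\cdot,\eta_\alpha^{-1})$ has no pole at $0$. So $Z_\alpha(1)$ vanishes at $\eta$, and Claim 1 applies. If $\eta_\alpha=1$, then $x=q_v$ in \eqref{E:N}, and $\mathsf N_v\phi_w=\mathsf N_v(q_v^{-1}\phi_{s_\alpha w})$ whenever $\ell(s_\alpha w)>\ell(w)$. In this case $\eta(t)^{-1}M_{s_\alpha}\psi^w$ depends only on the image of $(t,w)$ in $\Omega_{\{\alpha\}}$, and the claim follows from $b\in\Bd$.

By Claims 1 and 2, the later steps \eqref{E:M} have no pole at $\eta$ on vectors with component $\st$ at $\infty$. So $M_y\psi(\eta)=0$ for all $y\ne1$. Now (E1) and \eqref{E:omega} give $f_N(g)=\omega(g)b(g_f)$, which is harmonic. Thus the panel sums of $f$ have constant term zero, and they vanish by (E2). By Corollary \ref{C:theta} we have $f=\Theta(m)$ for some $m\in\St_\Gamma$. Lemma \ref{L:constant} gives $b=\partial\big((q-1)^rm\big)$.
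\end{proof}

\subsection{Congruences between cusp forms and the trivial representation}

Choose a prime $l\ne p$ and an isomorphism $\overline{\QQ}_l\simeq\CC$. Let $\hat G$ be the dual group. The next statement is a special case of \cite{Laf18} together with the local-global compatibility, and the compatibility with parabolic induction, in \cite[Thm.~0.1]{GeLa17}.

\begin{thm}(V.~Lafforgue, Genestier--Lafforgue)\label{T:laff}
Let $\pi$ be a cuspidal automorphic representation of $G(\bA)$ such that every $\pi_v$ has a parameter $\chi_v$. There is a continuous semisimple homomorphism $\sigma:\mathrm{Gal}(K^{\mathrm{sep}}/K)\to\hat G(\overline{\QQ}_l)$, defined over a finite extension of $\QQ_l$ and unramified almost everywhere, with the following property. At \emph{every} place $v$, the semisimplification of the restriction of $\sigma$ is unramified, with Frobenius class $\chi_v$.
\end{thm}

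We use geometric Frobenius elements. With the other convention, one replaces the representation $V_\lambda$ below by its dual. The following proposition is akin to Katz's theorem that constant Newton slopes force a filtration \cite{Kat79}, but its proof uses only $L$-functions.

\begin{prop}\label{P:cusp}
Let $\pi$ be as in Theorem \ref{T:laff}, with $\chi_\infty=\delta_\infty^{1/2}$. Then some $\chi_v$ is not $p$-trivial.
\end{prop}

\begin{proof}
Suppose that $q_v^{\langle\rho,\mu\rangle}\chi_v(\mu)\equiv1$ for all $v$ and $\mu$. Let $\lambda\in Y$ be dominant, and let $V_\lambda$ be the irreducible representation of $\hat G$ of highest weight $\lambda$. Let $\cF$ be the Tate twist of $V_\lambda\circ\sigma$ whose Frobenius eigenvalues at $v$ are $q_v^{\langle\rho,\lambda\rangle}\chi_v(\mu)$, with $\mu$ running over the weights of $V_\lambda$.

The eigenvalue $a_v$ belonging to $\mu=\lambda$ satisfies $a_v\equiv1$, and all others are divisible by $q_v$. Inertia at $v$ acts unipotently. The monodromy operator sends the $a_v$-eigenline to the eigenspace of $a_v/q_v$, which is zero. So the $a_v$-eigenline is fixed by inertia.

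Let $\cF'$ be the sum of those irreducible constituents of $\cF$ that have $a_v$ as an eigenvalue for at least one $v$. At every place, the Euler factor of $\cF'$ has integral coefficients and reduces to $(1-u^{\deg v})^{-1}$. Expanding the Euler product over effective divisors $\mathfrak d$, we get
\[L(\cF'\otimes\eta,u)=\sum_{\mathfrak d}a(\mathfrak d)\eta(\mathfrak d)u^{\deg\mathfrak d},\qquad a(\mathfrak d)\equiv1,\]
for every character $\eta$ of $\Pic C$ of finite order.

Suppose that no constituent of $\cF'$ is a character of $\Pic C$. Then no $\cF'\otimes\eta$ has geometric invariants or coinvariants. By Grothendieck's trace formula, all these $L$-functions are polynomials. By orthogonality of characters, the sum of $a(\mathfrak d)$ over any divisor class of large degree is then zero. But the effective divisors in such a class form a projective space over $\FF_q$, so the sum is $\equiv1$. This is a contradiction.

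Hence some constituent is a character $\vartheta$ of $\Pic C$ with $\vartheta(v)=a_v$ for one $v$. Since $|\vartheta|_p$ factors through the degree, all values of $\vartheta$ are units. So $\vartheta(v)=a_v$ for every $v$. As $a_\infty=1$, we get $a_v=1$ whenever $v$ is a principal prime of $A$.

There are infinitely many principal primes, so we can choose one at which $\pi_v$ is unramified. As $\lambda$ was arbitrary, $\chi_v=\delta_v^{1/2}$, and thus $\pi_v$ is trivial. By strong approximation $\pi$ consists of constant functions, which are not cuspidal.
\end{proof}

\begin{prop}\label{P:inj}
One has $(\ker\partial)_\fm=0$.
\end{prop}

\begin{proof}
By Corollary \ref{C:theta}, $\ker\partial$ is free of finite rank over $R$. Suppose that its localization is non-zero. The image of $\TT$ in its endomorphism ring is finite and flat over $R$, so $\fm$ lifts to a system of eigenvalues in $\overline{\QQ}_p\simeq\CC$. Applying $\Theta$ to an eigenvector, we get a complex harmonic cochain $f\ne0$ on which every $z_{v,\lambda}$, $v\ne\infty$, has eigenvalue $\equiv1$. By Lemma \ref{L:slopes}(ii) these eigenvalues come from $p$-trivial parameters $\chi_v$. At $\infty$ the function $f$ generates the Steinberg representation, and we put $\chi_\infty=\delta_\infty^{1/2}$. By Lemma \ref{L:constant}, $f_N=0$.

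Let $V$ be the $G(\bA)$-module generated by $f$. As a $G(K_v)$-module, it is generated by $I_v$-fixed vectors on which the centre of the Hecke algebra acts through $\chi_v$. So it is a sum of modules of finite length whose constituents have parameter $\chi_v$ \cite{Bor76}.

Choose $J$ minimal with $f_{N_J}\ne0$, allowing $J=\Delta$. Then $J\ne\emptyset$. Taking the constant term along $N_J$ and restricting to $G_J(\bA)$ is a non-zero map from $V$ to the space of cusp forms on $G_J$. That space is semisimple, so we get a non-zero map to an irreducible cuspidal representation $\pi$ of $G_J(\bA)$. It factors through the Jacquet module of $V$ along $N_J(K_v)$. By the geometric lemma, $\pi_v$ has parameter $(w_v\chi_v)|_{Y_J}$ for some $w_v\in W$. Here $\chi_v$ is the representative in the definition of $p$-triviality, so the element $\nu$ of Lemma \ref{L:slopes} is the restriction of $w_v\rho$.

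Changing $w_v$ by an element of $W_J$, we may assume $\langle w_v\rho,\alpha^\vee\rangle\ge1$ for all $\alpha\in J$. The cusp forms on $G_J$ of a fixed level form a finite-dimensional space spanned by $\ZZ$-valued functions of finite support \cite{Har74}. So their Hecke eigenvalues are algebraic integers. Apply Lemma \ref{L:slopes}(i) to $G_J$, with $\lambda$ the sum of its positive coroots. It forces $\langle w_v\rho,\alpha^\vee\rangle=1$ for all $\alpha\in J$.

Therefore every $\pi_v$ has a $p$-trivial parameter for $G_J$, and $\pi_\infty$ has the parameter of the trivial representation. This contradicts Proposition \ref{P:cusp} for $G_J$.
\end{proof}

Propositions \ref{P:surj} and \ref{P:inj} together give the result of this section.

\begin{thm}\label{T:boundary}
For every $\fn$, the boundary map induces an isomorphism $(\St_\Gamma)_\fm\simeq\Bd_\fm$.
\end{thm}

\section{The homology of the group of rational points}

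\begin{thm}\label{T:main}
For every Chevalley group $G$ and every $i>0$ one has $H_i(G(K),R)=0$.
\end{thm}

\begin{proof}
We induct on the rank, the case of rank zero being trivial. Let $F_\bullet$ be a free resolution of $R$ over $R[G(K)]$. For a complex $V$ of $R[G(K)]$-modules, let $\mathbf K(V)$ be the cone of the natural map
\[F_\bullet\otimes_{G(K)}V\longrightarrow V_{G(K)}.\]
We study the complex of $\TT$-modules $\mathbf K(D_\bullet\otimes\cC_\bullet)$ through the filtrations by degree of its two factors.

\underline{\textit{Claim 1.}} The localization $\mathbf K(D_\bullet\otimes\cC_\bullet)_\fm$ is acyclic.

Filtering $\cC_\bullet$, it suffices to treat $\mathbf K(D_\bullet\otimes R[G(\bA_f)/U'])$ for the groups $U'$ of \S3. Such a group contains some $U_\fn$ with index prime to $p$. So $R[G(\bA_f)/U']$ is a direct summand of $R[G(\bA_f)/U_\fn]$, compatibly with $\TT$ and $G(K)$, and we may assume $U'=U_\fn$.

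The source of the natural map then has homology $H_{*-r}(\Gamma,\St)$. By Corollary \ref{C:theta} this is $\St_\Gamma$, placed in degree $r$. By Lemma \ref{L:shell} the target has homology $\Bd$, placed in degree $r$. The induced map is $\partial$, and the claim follows from Theorem \ref{T:boundary}.

\underline{\textit{Claim 2.}} The inclusion $R=D_0\subset D_\bullet$ induces a quasi-isomorphism $\mathbf K(\cC_\bullet)\to\mathbf K(D_\bullet\otimes\cC_\bullet)$.

The quotient is filtered by the complexes $\mathbf K(R[G(K)/P_J(K)]\otimes\cC_\bullet)$ with $J\ne\Delta$. By Shapiro's lemma, such a complex is acyclic if the map $H_*(P_J(K))\to H_*((\cC_\bullet)_{P_J(K)})$ is an isomorphism. This holds by Lemma \ref{L:parabolic} and the induction hypothesis.

By the two claims, $\mathbf K(\cC_\bullet)_\fm$ is acyclic. Lemma \ref{L:parabolic} with $J=\Delta$ shows that $(\cC_\bullet)_{G(K)}$ has no homology in positive degrees. Hence $H_i(F_\bullet\otimes_{G(K)}\cC_\bullet)_\fm=0$ for $i>0$. The augmentation of $\cC_\bullet$ identifies $H_i(F_\bullet\otimes_{G(K)}\cC_\bullet)$ with $H_i(G(K),R)$, on which $\TT$ acts through $\deg$. Elements outside $\fm$ therefore act by units of $R$, and localization does not change this module. So it is zero.
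\end{proof}

\begin{cor}\label{C:fields}
Let $F$ be a field of transcendence degree one over $\FF_p$.
\begin{itemize}
\item[(i)] If $H$ is a split reductive group with simply connected derived group $G$, then $H_*(H(F),R)\to H_*((H/G)(F),R)$ is an isomorphism.
\item[(ii)] If $F$ is algebraically closed and $H$ is any connected reductive group over $F$, then $H_i(H(F),\FF_p)=0$ for all $i>0$.
\end{itemize}
\end{cor}

\begin{proof}
The field $F$ is a filtered union of global function fields, so Theorem \ref{T:main} holds over $F$. Part (i) follows from the extension $G(F)\to H(F)\to(H/G)(F)$. In (ii), $H(F)$ is the quotient of a group $G(F)\times(F^\times)^n$, with $G$ a Chevalley group, by a finite central subgroup of order prime to $p$. The group $F^\times$ is uniquely $p$-divisible, and hence $\FF_p$-acyclic.
\end{proof}

\begin{cor}
There is an isomorphism of graded modules
\[H_*(G(K),\St)\simeq\tilde H_*(K^\times,R)^{\otimes r}.\]
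\end{cor}

\begin{proof}
The module $H_{*-r}(G(K),\St)$ is the homology of the total complex of the cube $J\mapsto C_*(BP_J(K))$. By Lemma \ref{L:levi} and Theorem \ref{T:main}, we may replace $P_J(K)$ by $S_J(K)=(K^\times)^{\Delta\setminus J}$. The total complex is then quasi-isomorphic to the $r$-th tensor power of the cone of $C_*(BK^\times)\to R$. Since $\tilde H_*(K^\times,R)=\bigwedge^{\ge1}(K^\times\otimes R)$ is free, the K\"unneth formula applies.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(i)] Theorem \ref{T:main} fails for $F=\FF_p(s,t)$. The symbol $\{s,t\}$ is non-zero in $K_2(F)/p=H_2(\SL_3(F),\FF_p)$, as one sees by applying $d\log$.
\item[(ii)] We do not know whether Corollary \ref{C:fields}(ii) holds in higher transcendence degree. Non-split groups are not treated here either.
\end{itemize}
\end{rem}

\end{document}
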